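\documentclass[10pt,a4paper]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amssymb,enumitem}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\sH}{\mathsf H}
\newcommand{\sW}{\mathsf W}
\newcommand{\sE}{\mathsf E}
\newcommand{\GW}{\mathsf{GW}}
\newcommand{\PT}{\mathsf{PT}}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fs}{\mathfrak s}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\RHom}{\mathbf R\mathcal Hom}
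\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Arf}{Arf}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ch}{ch}

\title[Real stable pairs on Fano threefolds]{Real stable pairs and the real Gromov--Witten theory of Fano threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective threefold over $\R$ with a real orientation in the sense of Georgieva--Zinger. We orient the real loci of its moduli spaces of stable pairs, which yields real stable pair invariants in every curve class.

When $X$ is Fano, we show that the generating series of these invariants, with arbitrary primary insertions, is a Laurent polynomial in each class. After the change of variable $q=e^{-u/2}$ and a universal choice of signs, we express it through the real and complex Gromov--Witten invariants of all genera. This proves a real form of the MNOP correspondence for Fano threefolds, in particular for $\PP^3$.
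\end{abstract}
\maketitle

\section{Introduction}

\subsection{Real curves on threefolds}
The MNOP conjecture \cite{MNOP}, in the form given by Pandharipande--Thomas \cite{PT}, equates the Gromov--Witten invariants of a smooth projective threefold $X$ with its stable pair invariants. For primary insertions, Pardon \cite{Par} proved it whenever $-K_X$ is nef.

Suppose that $X$ is defined over $\R$, with complex conjugation $\sigma$. Signed counts of real rational curves go back to Welschinger \cite{Wel}, and Georgieva--Zinger \cite{GZ1} constructed real Gromov--Witten invariants in all genera. Their construction requires a \emph{real orientation} $(L,\psi,\fs)$. This consists of a real line bundle $L$ on $X$, a homotopy class of real isomorphisms $\psi\colon K_X^{-1}\cong L^2$, and a spin structure $\fs$ on $TX(\R)\oplus 2L_\R^{-1}$ for the orientation given by $\psi$. Real orientations exist, for example, on $\PP^3$ with either real structure and on real intersections of two quadrics in $\PP^5$. We put
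\[
k(\beta)=c_1(L)\cdot\beta=\tfrac12\,c_1(X)\cdot\beta .
\]
We denote by $\GW^\R_{g,\beta}(\mu_1,\dots,\mu_l)$ the connected real invariants with $l$ conjugate pairs of marked points, and by $\GW_{g,\beta}(\mu_1,\dots,\mu_l)$ the connected complex ones.

This raises the problem of a real MNOP correspondence. The formula of Georgieva--Ionel \cite{GI} for real local curves is a sum over self-conjugate partitions, as a count of real sheaves would be. On the side of sheaves, quadratic Donaldson--Thomas invariants have been studied in the class $\beta=0$ (see \cite{LV}). We have not found in the literature a comparison with real Gromov--Witten theory in non-zero classes.

\subsection{Real stable pair invariants}
Let $P_n(X,\beta)$ be the moduli space of stable pairs $\cO_X\to F$ with $[F]=\beta$ and $\chi(F)=n$.

\begin{theorem}[Theorem \ref{thm:orientation}]
Let $X$ be a real-oriented smooth projective threefold. For all $n$ and $\beta$, the real orientation determines an orientation of the virtual tangent complex over $P_n(X,\beta)(\R)$, and hence a virtual class
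\[
[P_n(X,\beta)(\R)]^{\vir}\in H_{2k(\beta)}\bigl(P_n(X,\beta)(\R)\bigr).
\]
\end{theorem}

Over $\C$, square roots of virtual canonical bundles were constructed in \cite{NO,JU}. We use a different construction, which depends only on a neighbourhood of the support of $F$.

For $\mu\in H^*(X,\Q)$ let $\tau(\mu)=\pi_*(\ch_2(\mathbb F)\cdot\mu)$, where $\mathbb F$ is the universal sheaf and $\pi$ is the projection to the moduli space. We define
\[
\PT^\R_{n,\beta}(\mu_1,\dots,\mu_l)=\int_{[P_n(X,\beta)(\R)]^{\vir}}\tau(\mu_1)\cdots\tau(\mu_l).
\]
The class $\tau(\mu)$ vanishes if $\deg\mu<2$ and is the number $\mu\cdot\beta$ if $\deg\mu=2$, so we only consider insertions of degree at least $3$.

\subsection{The real GW/stable pairs correspondence}
Call an effective class $\beta$ \emph{positive} if $c_1(X)\cdot\beta'>0$ for every effective $\beta'\neq0$ such that $\beta-\beta'$ is effective or zero (compare the superpositive classes of \cite{AJ}). All series in the variables $Q^\beta$ are taken modulo the classes which are not positive. If $X$ is Fano, nothing is discarded.

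Let $\mu=\sum_a x_ae_a$, where the $e_a$ form a homogeneous basis of $H^{\geq3}(X,\Q)$ and $x_a$ is a formal variable with the parity of $e_a$. For a multilinear invariant $I$ write $I(e^\mu)=\sum_l I(\mu,\dots,\mu)/l!$. Set
\[
\mathsf Z^\R(q)=1+\sum_{\beta\neq0}Q^\beta\sum_{n\in\Z}q^{\,n-k(\beta)}\,\PT^\R_{n,\beta}(e^\mu).
\]

\begin{theorem}[Theorem \ref{thm:BPS}, Corollary \ref{cor:GWPT}]\label{thm:main}
There are signs $\varepsilon(g,k)=\pm1$, depending only on $k$ and on the parity of $g$, with the following property. For every real-oriented smooth projective threefold $X$ and every positive class $\beta$, the coefficient of $Q^\beta$ in $\mathsf Z^\R(q)$ is a polynomial in $q^{-1}-q$. Moreover
\begin{multline}\label{eq:main}
\log \mathsf Z^\R(e^{-u/2})=\sum_{\beta\neq0}\sum_{g\geq0}\varepsilon(g,k(\beta))\,\GW^\R_{g,\beta}(e^\mu)\,u^{g-1+k(\beta)}Q^\beta\\
+\frac12\sum_{\alpha\neq0}\sum_{g\geq0}\GW_{g,\alpha}(e^{\mu-\sigma^*\mu})\,(iu)^{2g-2+2k(\alpha)}Q^{\alpha-\sigma_*\alpha}.
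\end{multline}
\end{theorem}

The second sum accounts for pairs of conjugate curves. The signs $\varepsilon$ compare our orientation conventions with those of \cite{GZ1}, and we do not compute them. In a fixed class they amount to one overall sign for the even genera and one for the odd genera. Together with the complex correspondence, Theorem \ref{thm:main} therefore expresses the primary real Gromov--Witten invariants of a Fano threefold through moduli of sheaves. We do not treat classes with $c_1(X)\cdot\beta=0$, descendents, or real point constraints.

Niu--Zinger \cite{NZ} converted the invariants $\GW^\R_{g,\beta}$ into signed counts $\sE^\R_{h,\beta}$ of embedded real curves of genus $h$. They observed that their tables for $\PP^3$ respect the classical genus bounds. Our method gives a bound in every degree.

\begin{corollary}[Corollary \ref{cor:vanishing}]
If $\beta$ is positive and $P_{1-h}(X,\beta)$ has no real point, then $\sE^\R_{h,\beta}=0$ for all insertions. For $\PP^3$ this holds in degree $d$ whenever $h>(d-1)(d-2)/2$.
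\end{corollary}

\subsection{Proof of the main theorem}
In Section \ref{sec:orient} we reduce the orientation problem to a virtual bundle on the support of $F$. Trivializing this bundle gives an orientation. Its dependence on the trivialization is cancelled by the Arf invariant of a surface surrounding the real part of the support. In Section \ref{sec:compare} we compare the result with the Georgieva--Zinger orientation on embedded curves.

To make curves regular we use Pardon's idea \cite{Par} of regluing the threefold near a divisor. He patches such deformations over a simplicial base. The real points of a Chow variety lie in an affine open set, and this lets us use one holomorphic family instead (Section \ref{sec:deform}). The outcome is an integrable complex structure, depending on the curve, for which only finitely many smooth real curves meet the constraints.

In Section \ref{sec:count} we compute the contribution of each such curve, by counting the real zeros of a tautological section on its symmetric powers. A cobordism then carries these curves to those of a generic almost complex structure, where the formulas of \cite{NZ,Zi} apply.

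\subsection*{Conventions}
A real structure on a complex space $Y$ is an antiholomorphic involution, always denoted by $\sigma$, with fixed locus $Y(\R)$. Sheaves, maps and cycles are \emph{real} if they are $\sigma$-equivariant. A real bundle $V$ on $Y$ gives a bundle $V_\R$ of real vector spaces on $Y(\R)$. We give $L$ the holomorphic structure for which $\psi$ is holomorphic. We write $(\cdot)^\vee$ for the derived dual, and tensor products and pullbacks of complexes are derived. If $\mathcal A$ is a real complex with coherent, compactly supported cohomology, $\sH(\mathcal A)$ is the invariant part of $\mathbf R\Gamma(\mathcal A)$, regarded as a virtual real vector space. A \emph{doublet} is a disjoint union $C_+\sqcup\sigma C_+$ with $C_+$ a connected curve.

\section{Real virtual classes}

\subsection{Zero loci}\label{sec:vfc}
For schemes, virtual classes with values in motivic theories were constructed by Levine \cite{Le}. We need analytic families, and give a direct construction.

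Let $P\to B$ be a real map from a complex analytic space to a complex manifold, with a real relative perfect obstruction theory $\mathbb E\to\mathbb L_{P/B}$. A compact subset of $P(\R)$ has a basis of invariant Stein neighbourhoods \cite[Ch.~III]{GMT}. After shrinking around such a subset, $P$ is closed in an invariant Stein open set $A\subset B\times\C^e$, with ideal $\mathcal I$. The obstruction theory is then represented by a map
\begin{equation}\label{eq:chart}
[V^*|_P\to\Omega_{A/B}|_P]\longrightarrow[\mathcal I/\mathcal I^2\to\Omega_{A/B}|_P]
\end{equation}
which is the identity in degree $0$ and surjective in degree $-1$, where $V$ is a real bundle on $A$. By Cartan's Theorem B the map in degree $-1$ lifts to a real section $s$ of $V$, and $P=Z(s)$ after shrinking $A$.

Suppose that $B(\R)$ is oriented and that $\det\mathbb E^\vee$ is oriented over $P(\R)$. Then $V_\R$ is oriented relative to $A(\R)$ near $P(\R)$. Capping the pullback by $s$ of its Thom class with the fundamental class of $A(\R)$ defines an integral $\int_{[P(\R)]^{\vir}}$ on compactly supported cohomology.

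This integral does not depend on the choices. For a fixed embedding, an isomorphism between two representatives \eqref{eq:chart} can be changed by a homotopy so that it is the identity in degree $0$ and commutes with the maps to $\mathcal I/\mathcal I^2$. It then identifies the two bundles, and the two sections differ by an element of $\mathcal I^2V$. The segment joining them has constant zero locus near $P$. Two embeddings are dominated by their product. Passing to the product replaces $s$ by $(s,w-g)$, where $w$ denotes the new coordinates and $g$ extends $w|_P$ to $A$, and this does not change the integral.

Two properties follow from the definition.
\begin{enumerate}[label=(V\arabic*)]
\item\label{V1} Let $t$ be a real coordinate on $B=\C^r\times\{|t|<2\}$. If the support of a class is compact over $[0,1]$, its integrals over the fibres $t=0$ and $t=1$ agree.
\item\label{V2} If $P$ is smooth, with absolute obstruction bundle $\mathrm{Ob}$, then $[P(\R)]^{\vir}=e(\mathrm{Ob}_\R)\cap[P(\R)]$. Here both factors have coefficients in the orientation system of $P(\R)$.
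\end{enumerate}

\subsection{Moduli of stable pairs}\label{sec:pairs}
Let $\cX\to B$ be a holomorphic submersion of relative dimension three. We use the following facts, due to \cite{PT,HT} in the algebraic setting; for the analytic setting see \cite{Par}. Stable pairs with compact support in the fibres form a separated analytic space $P(\cX/B)$, compatibly with base change and with open embeddings of threefolds. The part $P_n(\cX/B)$ where $\chi(F)=n$ is proper over the relative space of compact $1$-cycles. There is a relative perfect obstruction theory whose virtual tangent complex at $I=[\cO\to F]$ is $\mathbf R\Gamma(\cT)$, where
\[
\cT=\RHom(I,I)_0[1].
\]
These constructions are canonical, so they are real when $\cX\to B$ is.

The triangle $F[-1]\to I\to\cO$ gives exact triangles
\begin{equation}\label{eq:triangles}
\RHom(I,F)\to\cT\to F^\vee[2],\qquad F^\vee\otimes F\to F\to\RHom(I,F).
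\end{equation}

\begin{lemma}\label{lem:T}
Let $C$ be a local complete intersection curve with normal bundle $N$, and $\fd$ an effective Cartier divisor on $C$. For the pair $\cO\to\cO_C(\fd)$, the cohomology sheaves of $\cT$ lie in degrees $0$ and $1$, and
\[
0\to\cO_\fd(\fd)\to\mathcal H^0(\cT)\to N\to0,\qquad \mathcal H^1(\cT)=\det N|_\fd .
\]
In particular $\cT=N$ if $\fd=0$.
\end{lemma}
\begin{proof}
The cohomology sheaves of $F^\vee\otimes F$ are $\cO_C$, $N$ and $\det N$. So $\RHom(I,F)$ has the displayed extension in degree $0$ and $\det N$ in degree $1$. Moreover $F^\vee[2]=\det N(-\fd)$. The connecting map to $\det N$ is, up to sign, the map $\mathcal Ext^2(F,\cO)\to\mathcal Ext^2(F,F)$ induced by the section, which is the natural inclusion.
\end{proof}

\section{Orientations}\label{sec:orient}

\subsection{Virtual vector spaces}\label{sec:rules}
We use Deligne's categories of virtual bundles and graded determinant lines \cite{De}, with sign conventions fixed once and for all. Two operations on a real vector space $E$ will be needed. An inner product identifies the orientations of $E^*$ and $E$. The space $2E=E\otimes_\R\C$ has a complex orientation. Both operations are additive in exact sequences and continuous in families, so they extend to virtual vector spaces.

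Suppose that $E$ is itself complex, of complex dimension $j$. The first operation is antilinear, so it changes the complex orientation by $(-1)^j$. The second gives $(-1)^j$ times the sum of the complex orientations of the two copies of $E$.

\subsection{Virtual bundles on real curves}
Let $Z$ be a projective $\R$-scheme of dimension at most one. Let $G$ be a virtual bundle of rank zero on $Z$, with a trivialization of $\det G$. A \emph{framing} of $G$ is an isomorphism $\gamma\colon0\to G$ of virtual bundles inducing this trivialization.

Framings exist. Write $G=V_0-V_1$ with $V_0,V_1$ of rank $e$. For $m\gg0$, a general choice of $e-1$ real sections of $V_i(m)$ is everywhere independent, as dependence is a condition of codimension two. The sequences
\[
0\to\cO(-m)^{e-1}\to V_i\to(\det V_i)((e-1)m)\to0
\]
and the isomorphism $\det V_0\cong\det V_1$, adjusted by a sign if necessary, give a framing. The same argument works over $\C$. If $(Z,G)$ is a fibre of a projective family, flat or not, the sections extend for $m\gg0$, and so does this framing.

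A framing $\gamma$ gives a spin structure $s_\gamma$ on the oriented virtual bundle $G_\R$ over $Z(\R)$. For every coherent sheaf $F$ on $Z$ it also orients $\sH(G\otimes F)$. Let $C_i$ be the normalizations of the integral curves in $Z$ and $m_i$ the multiplicities of $F$ along them, and put
\[
[F]_\R=\sum_im_i[C_i(\R)]\in H_1(Z(\R),\Z/2).
\]
The next lemma is a counterpart, for coherent sheaves, of the rule by which spin structures orient real Cauchy--Riemann operators \cite{GZ1}.

\begin{lemma}\label{lem:SK1}
The orientations of $\sH(G\otimes F)$ given by two framings $\gamma,\gamma'$ differ by $(-1)^{\langle s_{\gamma'}-s_\gamma,\,[F]_\R\rangle}$.
\end{lemma}
\begin{proof}
The framings differ by an element $x\in K_1(Z)$ of determinant $1$. It defines a map $Z(\R)\to SO$ up to homotopy, and hence a class $w(x)\in H^1(Z(\R),\Z/2)$, which is $s_{\gamma'}-s_\gamma$. The orientations differ by the sign of the pushforward of $x\cdot[F]$ to $K_1(\R)=\R^*$.

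This sign and $\langle w(x),[F]_\R\rangle$ are both additive in $x$ and in $F$. If $F$ is the structure sheaf of a closed point, both are trivial, because $K_1$ of a field is detected by the determinant. By d\'evissage and the projection formula we may therefore assume that $Z$ is a smooth integral curve and $F=\cO_Z$.

The element $x$ is trivial at the generic point. By the localization sequence it is a sum of pushforwards of units $a\in\R(p)^*$ at closed points $p$, and we may assume that it is one of them. Its pushforward to $\R^*$ is the norm of $a$. If $p$ is not real, the norm is positive, and $w(x)=0$ because $x$ is trivial on $Z\setminus\{p\}$. If $p$ is real, then $x=\{a\}\cdot([\cO]-[\cO(-p)])$. Thus $w(x)=0$ for $a>0$ and $w(x)=w_1(\cO(p)_\R)$ for $a<0$. The last class has value $1$ on $[Z(\R)]$.
\end{proof}

\subsection{The orientation of a stable pair}
Let $X$ be a real-oriented complex threefold, not necessarily compact, and $\cO_X\to F$ a real stable pair with compact support. Put $T=\sH(\cT)$. By \eqref{eq:triangles} and Serre duality,
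\[
T=\sH(F)-\sH(F\otimes L^{-2})^*-\sH(F^\vee\otimes F).
\]
Define
\[
G_F=F^\vee+\cO_X+L^{-2}-2L^{-1},\qquad \sW_F=\sH(F)-\sH(F\otimes L^{-1}).
\]
Removing the dual as in Section \ref{sec:rules} identifies the orientations of the two sides of
\begin{equation}\label{eq:star}
T+\sH(G_F\otimes F)\simeq2\sW_F,
\end{equation}
and the right-hand side has its complex orientation.

The determinant of $F^\vee$ is trivial off the support of $F$. This trivialization extends uniquely over $X$, also in families, since the support has codimension two in every fibre. So $G_F$ has rank zero and trivialized determinant. Choose a real compact curve $Z\subset X$, possibly non-reduced, which supports $F$ scheme-theoretically and has the same underlying set. Choose a framing $\gamma$ of $G_F|_Z$. Through \eqref{eq:star} it gives an orientation $o_\gamma$ of $T$.

Extend $s_\gamma$ to a small compact neighbourhood $U\subset X(\R)$ of $Z(\R)$ with smooth boundary. On $\partial U$ the complex $F^\vee$ is acyclic and the line bundle $L_\R^{-2}$ is oriented. There $s_\gamma$ is therefore a spin structure on $-2L_\R^{-1}$. Adding $\fs$ gives a spin structure on $TX(\R)|_{\partial U}$, hence on the closed surface $\partial U$. Let $a(\gamma)\in\Z/2$ be its Arf invariant. It is independent of $U$, because the boundaries of two nested neighbourhoods are spin bordant. This correction is a version of the quadratic function of Gaiotto--Kapustin \cite{GK}, and plays the role of the spinor states of \cite{Wel}.

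\begin{theorem}\label{thm:orientation}
The orientation
\[
o(F)=(-1)^{a(\gamma)}\,o_\gamma
\]
of $T$ is independent of $Z$ and $\gamma$. It depends only on the real-oriented germ of $X$ along the support of $F$. It is continuous in real analytic families of real-oriented threefolds and stable pairs.
\end{theorem}
\begin{proof}
Framings restrict from a larger curve to a smaller one, so we may fix $Z$. Let $\gamma'$ be another framing and $\alpha=s_{\gamma'}-s_\gamma\in H^1(U,\Z/2)$. By Lemma \ref{lem:SK1} we must show that
\begin{equation}\label{eq:arf}
a(\gamma')-a(\gamma)=\langle\alpha,[F]_\R\rangle .
\end{equation}
Since $Z(\R)$ is a graph, after shrinking $U$ we can choose a spin structure $\lambda$ on $2L_\R^{-1}|_U$. Together with $\fs$ it gives a spin structure $\theta$ on $U$. Together with $s_\gamma$ it gives one on $F^\vee_\R|_U$. On $\partial U$, the latter differs from the spin structure given by acyclicity by a class $x\in H^1(\partial U,\Z/2)$. Setting $\mathfrak q(y)=\Arf(\theta|_{\partial U}+y)$, we have $a(\gamma)=\mathfrak q(x)$ and $a(\gamma')=\mathfrak q(x+\alpha)$.

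The function $\mathfrak q$ vanishes on the classes which extend to $U$, and it is a quadratic refinement of the intersection form \cite{At}. Therefore
\[
a(\gamma')-a(\gamma)=\langle x\cup\alpha,[\partial U]\rangle=\langle\delta x\cup\alpha,[U,\partial U]\rangle,
\]
where the coboundary $\delta x$ is the relative class $w_2(F^\vee_\R)\in H^2(U,\partial U;\Z/2)$. This class comes from
\[
H^2(U,U\setminus Z(\R);\Z/2)=H_1(Z(\R),\Z/2),
\]
so it is determined by its multiplicities at general points of the edges of $Z(\R)$. At a general point of $C_i(\R)$, the sheaf $F$ is an iterated extension of $m_i$ copies of the structure sheaf of a smooth curve. The Koszul complex of each copy has winding number $\pm1$ on a normal circle and contributes $1$ to $w_2$. Hence $\delta x$ is dual to $[F]_\R$, which proves \eqref{eq:arf}.

Locality is clear from the construction. In a family, the Fitting support of the sheaf is proper with one-dimensional fibres, so it is locally projective over the base. A framing can thus be chosen over a neighbourhood of any real point of the base. Then $o_\gamma$ is continuous. In a smooth local trivialization of the real loci, the same $U$ serves for all nearby fibres, so $a(\gamma)$ is locally constant.
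\end{proof}

\subsection{Modifications at non-real points}
Let $S\subset X$ be a finite set disjoint from $\sigma S$. The real sections of a real coherent sheaf supported on $S\cup\sigma S$ form a complex vector space, by projection to the stalks at $S$. The resulting orientations are compatible with exact sequences. Hence a real morphism $\mathcal A\to\mathcal A'$ whose cone is supported on $S\cup\sigma S$ identifies the orientations of $\sH(\mathcal A)$ and $\sH(\mathcal A')$, compatibly with composition and with exact triangles. We call this the identification \emph{along $S$}.

\begin{lemma}\label{lem:signs}
The orientation $o$ has the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item It is multiplicative for real pairs with disjoint supports.
\item If $F=F_+\oplus\sigma F_+$ with disjoint supports, then $o(F)$ is $(-1)^{\chi(F_+)+k([F_+])}$ times the complex orientation of the virtual tangent space at $F_+$.
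\item Let $F\subset F'$ be real pairs with the same section. Suppose that $F'/F$ is supported on $S\cup\sigma S$ and has length $j$ on $S$. Then $o(F')=(-1)^jo(F)$ along $S$.
\item Let $C\subset X$ be a real curve whose singularities are two conjugate nodes, and let $S$ be one of them. Let $e\colon\widetilde X\to X$ be a real local biholomorphism in which the normalization $\widetilde C$ embeds. Then $o(\cO_{\widetilde C})=-o(\cO_C)$ along $S$.
\end{enumerate}
\end{lemma}
\begin{proof}
Every step of the construction is additive and the virtual dimensions are even, which gives (a). In (b) we have $Z(\R)=\emptyset$, and every step is complex linear except for the two operations of Section \ref{sec:rules}. These contribute $(-1)^{\chi(F_+\otimes L^{-2})}=(-1)^{\chi(F_+)}$ and $(-1)^{k([F_+])}$.

For (c) and (d) we use the following observation. Let $H$ be a perfect complex of rank zero on $Z_\C$, with trivialized determinant. Suppose that $H$ is acyclic near $Z(\R)$, compatibly with this trivialization. A complex framing of $H$ gives a framing of its pushforward $\Res H$ to $Z$, and this induces the complex orientation on $\sH(\Res H\otimes F)$. Over $Z(\R)$ it differs from the trivialization given by acyclicity by a map to $SL(\C)$, which is null-homotopic. So adding it to a framing does not change the Arf invariant.

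In (c), choose $Z$ supporting $F'$, and let $R$ be the part of $F'/F$ on $S$. Then $G_{F'}=G_F+\Res R^\vee$. Frame $G_{F'}$ by adding a complex framing of $R^\vee|_{Z_\C}$ to a framing of $G_F$. The two Arf invariants agree. In
\[
\sH(G_{F'}\otimes F')=\sH(G_F\otimes F)+\sH(G_F\otimes F'/F)+\sH(\Res R^\vee\otimes F')
\]
the framings orient the last two terms by their complex structures. So the orientations of the first two terms agree along $S$. It remains to compare the isomorphisms \eqref{eq:star}. The difference $\sW_{F'}-\sW_F$ has complex dimension zero and contributes no sign. The space from which we removed the dual changes by $H^0(R\otimes L^{-2})$, on which Serre duality is complex linear. This contributes $(-1)^j$.

In (d), put $F'=e_*\cO_{\widetilde C}$. By (c), $o(F')=-o(\cO_C)$. Near $\widetilde C$, the sheaf $e^*F'$ is the direct sum of $\cO_{\widetilde C}$ and the structure sheaves of the other branches through the preimages of the nodes. Thus on $\widetilde C$ we have $e^*G_{F'}=G_{\cO_{\widetilde C}}+\Res H$, with $H$ supported over $S$. The spaces $\sW$ and the Serre dualities for $F'$ and for $\cO_{\widetilde C}$ are the same. The projection formula and the observation give $o(F')=o(\cO_{\widetilde C})$ along $S$.
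\end{proof}

\section{Comparison with real stable maps}\label{sec:compare}

\subsection{Real Gromov--Witten theory}
We follow the conventions of \cite{GZ1,GZ2,NZ} and use their orientation only for connected domains. Other conventions, and disconnected domains, are discussed in \cite{GZ3}. We need three results.
\begin{enumerate}[label=(G\arabic*)]
\item\label{G1} \cite[Thms.~1.3, 1.4]{GZ1} A real orientation gives an orientation $o_{\GW}$ of the moduli space of real stable maps. It is continuous across the nodal strata, including the walls between topological types of real domains. At a map $f$ it is constructed from the domain, the Cauchy--Riemann operator on $f^*TX$ and the pullback of the real orientation. It therefore makes sense for germs of targets and for families of almost complex structures.
\item\label{G2} \cite[Thm.~1.2]{GZ2} Gluing two conjugate pairs of points into a conjugate pair of nodes reverses $o_{\GW}$. In this comparison, the tangent lines at the two branches of one node, their tensor product and the tangent space of $X$ at that node have their complex orientations.
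\item\label{G3} \cite[Thm.~1.1]{NZ}, \cite[Thm.~1.5]{Zi} Let $k=k(\beta)>0$. Let $\sE^\R_{h,\beta}$ be the number of connected embedded real curves of genus $h$ and class $\beta$ meeting generic cycles dual to the insertions, for a generic real compatible almost complex structure, counted with the signs given by $o_{\GW}$. Let $\sE_{h,\beta}$ be the complex analogue. These numbers are independent of the choices, and
\begin{align*}
\sum_g\GW^\R_{g,\beta}\,u^{g-1+k}&=\sum_h\sE^\R_{h,\beta}\,\bigl(2\sinh(u/2)\bigr)^{h-1+k},\\
\sum_g\GW_{g,\beta}\,u^{2g-2+2k}&=\sum_h\sE_{h,\beta}\,\bigl(2\sin(u/2)\bigr)^{2h-2+2k}.
\end{align*}
\end{enumerate}

\subsection{Universality of the sign}
Let $C$ be a connected real nodal curve embedded in a real-oriented complex threefold, with normal bundle $N$. Near $C$, the spaces of stable maps and of stable pairs both coincide with the Douady space, and both have virtual tangent space $\sH(N)$. Write $o(\cO_C)=\varepsilon(C)\,o_{\GW}$.

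\begin{prop}\label{prop:epsilon}
The sign $\varepsilon(C)$ is a function $\varepsilon(h,k)$ of the arithmetic genus $h$ and of $k=\deg L|_C$. It satisfies $\varepsilon(h+2,k)=\varepsilon(h,k)$.
\end{prop}
\begin{proof}
By Theorem \ref{thm:orientation} and \ref{G1}, $\varepsilon$ is locally constant in real families of curves and threefolds. A nodal curve can be smoothed by deforming its neighbourhood, so we first treat smooth curves.

\textbf{Step I:} \emph{$\varepsilon$ depends only on the topological type of $(C,\sigma,L)$.} By deformation to the normal cone we may assume that $X=\Tot(N)$, with $\det N\cong K_C\otimes L^2$. Real bundles on a connected real curve are classified topologically by the rank, the degree and $w_1$ on each oval \cite{BHH}. So $N$ is topologically $\cO\oplus(K_C\otimes L^2)$, and the isomorphism can be chosen compatibly with $\psi$.

Any two spin structures $\fs$ are related by a smooth real automorphism of $N$ of determinant one. Indeed, on a chosen oval take the generating loop of $SL_2(\R)$, contract it in $SL_2(\C)$ on one side of the oval, and extend by symmetry. Finally, the real holomorphic structures on $N$ with given determinant form an affine space, and the pairs $(C,L)$ of a given topological type form a connected family.

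\textbf{Step II:} \emph{nodal transitions.} Let $C_0$ be a real nodal curve with a real line bundle $L$. Choose a real one-parameter smoothing of $C_0$ with smooth total space $Y$, and extend $L$ to $Y$. The threefold
\begin{equation}\label{eq:model}
X=\Tot_Y(K_Y\otimes L^2)
\end{equation}
has $K_X^{-1}=L^2$. A spin structure $\fs$ exists near $C_0$, since $C_0(\R)$ is a graph. Hence $\varepsilon$ takes the same value on $C_0$ and on the real fibres on its two sides.

Start from a smooth $(C,L)$. We may contract to a node the preimage of a properly embedded arc of $C/\sigma$, or an oval on which $L_\R$ is orientable. In both cases $L$ is trivial as a real bundle on the contracted circle, so it descends topologically. Passing to the other side cuts $C/\sigma$ along the arc and reglues it with a half twist, or removes the oval.

Arcs joining different ovals reduce us to curves with at most one oval. For these, $k$ determines the type of $L$. In genus $h$ there are at most three such curves: dividing with one oval, non-dividing with one oval, and without ovals. The last requires $k$ to be even. If the first two both exist, a non-separating arc takes the first to the second. If $k$ is even, removing the oval takes either of them to the third. So $\varepsilon$ depends only on $(h,k)$.

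\textbf{Step III:} \emph{periodicity.} In \eqref{eq:model}, take $C_0$ with two conjugate nodes and connected normalization $\widetilde C$ of genus $h$. Then $\varepsilon(C_0)=\varepsilon(h+2,k)$. The comparison in \ref{G2} comes from exact sequences of sheaves whose extra terms are supported at the nodes and have their complex orientations. It is therefore the identification along $S$ of Lemma \ref{lem:signs}(d). Under it both $o$ and $o_{\GW}$ change sign, so $\varepsilon(C_0)=\varepsilon(\widetilde C)=\varepsilon(h,k)$.
\end{proof}

\section{A complex structure depending on the curve}\label{sec:deform}

From now on $X$ is projective, with complex structure $J$ and a K\"ahler form $\omega$ such that $\sigma^*\omega=-\omega$. Fix a positive class $\beta$ and put $k=k(\beta)$. Fix classes $\mu_1,\dots,\mu_l$ of degrees $d_j\geq3$ with $\sum_j(d_j-2)=2k$; without this equality the invariants vanish. After replacing the $\mu_j$ by multiples, they are dual to closed oriented submanifolds $\Gamma_j\subset X$. We take these in general position with respect to each other, to their conjugates and to $X(\R)$. The support of a cycle $z$ is denoted by $|z|$.

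\subsection{The family}
Let $\mathcal Z$ be the compact space of real effective algebraic cycles of class $\beta$. It lies in a real affine open subset $\mathcal Z^\circ$ of the Chow variety, namely the complement of a quadric without real points. Choose a real closed embedding $\iota\colon\mathcal Z^\circ\to\C^r$, with $r$ even, and put
\[
K=\{(\iota(z),x): z\in\mathcal Z,\ x\in|z|\}\subset\R^r\times X.
\]
A general real hypersurface section $D\subset X$ of large degree $m$ contains no component of a cycle of class $\beta$. Indeed these components form a bounded family, and containing one of them imposes at least $m+1$ conditions. The subvariety
\[
\{(\iota(z),x): z\in\mathcal Z^\circ,\ x\in|z|\cap D\}\subset\C^r\times X
\]
is then finite over $\mathcal Z^\circ$, hence affine. By Siu's theorem \cite{Siu} it has a Stein neighbourhood $V$. We replace $V$ by $V\cap\sigma V$.

Let $\rho$ be the squared norm of the equation of $D$, for an invariant metric scaled so that $K\cap\{\rho\leq4\}\subset V$. Choose invariant open sets
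\[
K\subset\Omega'\Subset\Omega\Subset\C^r\times X,\qquad \overline\Omega\cap\{\rho\leq4\}\subset V,
\]
and an invariant open set $A\Subset V\cap\{\rho>0\}$ containing $\overline\Omega\cap\{2\leq\rho\leq4\}$. Let $\mathfrak B$ be the separable Banach space of real sections of $TX$ which are continuous on $\overline A$ and holomorphic on $A$.

Since $V$ is Stein, $TX|_V$ has a holomorphic connection, which we make real by averaging. Let $\exp$ be its exponential map along the fibres of $V\to\C^r$. Fix a smooth function $\kappa\colon\R\to[0,1]$ equal to $0$ on $(-\infty,2]$ and to $1$ on $[3,\infty)$. For small $v\in\mathfrak B$ the map
\[
\Phi_v=\exp\bigl(\kappa(\rho)\,v\bigr)\colon\Omega\cap\{\rho<4\}\to V
\]
is a local diffeomorphism over $\C^r$. It is the identity near $D$ and is holomorphic where $\rho>3$.

Give $\Omega\times\{t\in\C:|t|<2\}$ the product complex structure where $\rho>3$, and the one pulled back by $(y,t)\mapsto(\Phi_{tv}(y),t)$ where $\rho<4$. The two agree on the overlap. Restricting to $\Omega'$, we obtain a real holomorphic submersion
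\begin{equation}\label{eq:family}
\cX=\Omega'\times\{|t|<2\}\longrightarrow B=\C^r\times\{|t|<2\}.
\end{equation}
Its fibres over $t=0$ are open subsets of $(X,J)$. It inherits a real orientation by homotopy.

For $b\in\R^r$, cut off the complex structure of the fibre over $(b,1)$ between $\Omega'$ and $\Omega$. This gives a real almost complex structure $J_{b,v}$ on all of $X$, which is the above integrable one on $\Omega'_b$. It depends smoothly on $(b,v)$, and it tends to $J$ as $v\to0$, uniformly in $b$.

The periods $z\mapsto\int_z\eta$ of smooth $2$-forms separate the points of $\mathcal Z$. By the Stone--Weierstrass theorem there is an $\R^r$-valued polynomial $p$ in finitely many periods, so close to $\iota$ on $\mathcal Z$ that
\[
\{p(z)\}\times|z|\subset\Omega'\qquad\text{for all }z\in\mathcal Z.
\]
The function $p$ is defined on all $2$-cycles of $X$. By a $J'$-holomorphic cycle we mean a positive integral combination of irreducible $J'$-holomorphic curves.

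\begin{lemma}\label{lem:confine}
There are a contractible neighbourhood $\mathcal U$ of $J$ among real $\omega$-tame almost complex structures and a compact set $K'\subset\Omega'$ with the following property. Let $J'\in\mathcal U$ and let $z$ be a real $J'$-holomorphic cycle of class $\beta$. Then the class of every component of $z$ is effective with $c_1>0$, and no component lies in $D$. Moreover $\{p(z)+c\}\times|z|\subset K'$ for all $c$ in a fixed neighbourhood of $0\in\R^r$.
\end{lemma}
\begin{proof}
Let $K'$ be a compact neighbourhood in $\Omega'$ of the union of the sets $\{p(z)\}\times|z|$, for $z\in\mathcal Z$. Suppose that there are counterexamples $z_i$ with $J'_i\to J$ and $c_i\to0$. Their areas are bounded. We apply the compactness theorem for pseudo-holomorphic cycles, which needs no bound on the genus \cite{DW1}. After passing to a subsequence, the $z_i$ and any chosen components of them converge, as currents and in the Hausdorff sense, to holomorphic cycles of the same classes. The limit of the $z_i$ lies in $\mathcal Z$. This contradicts the positivity of $\beta$, the choice of $D$ or the choice of $K'$.
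\end{proof}

\subsection{Transversality}
All parameters $v$ and $c$ below are small enough for Lemma \ref{lem:confine} to apply.

\begin{definition}
Let $(J_b)_{b\in\R^r}$ be a smooth family in $\mathcal U$ and let $c\in\R^r$. A \emph{solution} is a real $J_b$-holomorphic cycle $z$ of class $\beta$ which meets every $\Gamma_j$, where
\begin{equation}\label{eq:graph}
b=p(z)+c.
\end{equation}
It is \emph{regular} if $z$ is a smooth embedded curve $C$ of multiplicity one, possibly disconnected, which meets each $\Gamma_j$ once, and if the Cauchy--Riemann equation, \eqref{eq:graph} and the incidence conditions together cut out $(b,C)$ transversally.
\end{definition}

We record the dimension count. Let $f\colon\Sigma\to X$ be the normalization of $|z|$. Fix the topological type of $(\Sigma,\sigma)$ and the multiplicities of $z$.
\begin{enumerate}[label=(D\arabic*)]
\item\label{D1} The pairs $(b,f)$ satisfying \eqref{eq:graph} have expected dimension $c_1(X)\cdot f_*[\Sigma]$. This is $2k$ if $z$ is reduced. Otherwise it is at most $2k-2$, since $c_1$ is positive and even on each component.
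\item\label{D2} Meeting the $\Gamma_j$ imposes $2k$ conditions. It imposes at least one more if some $\Gamma_j$ is met twice, if one of the points of $\Sigma$ involved is real, or if two of them are equal or conjugate.
\item\label{D3} A double point of $f$ on $X(\R)$, with two real or two conjugate branches, imposes one condition. Every other failure of $f$ to be an embedding, including a tangency at such a point, imposes at least two.
\end{enumerate}

\begin{prop}\label{prop:generic}
For $(v,c)$ in a residual subset of a small ball of $\mathfrak B\times\R^r$, all solutions for $((J_{b,v})_b,c)$ are regular, and there are finitely many of them.
\end{prop}
\begin{proof}
Consider the universal space of quadruples $(v,c,b,f)$ as above. By Lemma \ref{lem:confine}, $f$ maps to a fibre of \eqref{eq:family}, with tangent bundle $T$. The set $f^{-1}(D)$ is finite and meets every component of $\Sigma$.

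Let $w$ be a real meromorphic section of $TX$ on $V$ with poles along $D$. The derivative of $\exp$ in the vector variable is invertible at $v$. So there is a variation of $v$ in $\mathfrak B$ which changes the gluing map $\exp(v)$, to first order, by the flow of $w$. The obstruction to deforming $f$ along this variation is the \v Cech class of $f^*w$ for the cover of $\Sigma$ by $\{\rho<4\}$ and $\{\rho>3\}$. This is the class in $H^1(\Sigma,f^*T)$ of the principal parts of $f^*w$ along $f^{-1}(D)$.

The map $f$ is generically injective. Hence, at a point of $|z|\cap D$, inverting the equation of $D$ in the local ring of $|z|$ gives the product of the fields of meromorphic germs of the branches. By Cartan's Theorem B, the Laurent expansions of $f^*w$ along $f^{-1}(D)$ can therefore be prescribed to any finite order, subject only to reality. At the same time we can make $w$ vanish to any order at finitely many points off $D$.

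For every real effective divisor $E$ on $\Sigma$, the group $H^1(\Sigma,f^*T(-E))$ is spanned by principal parts along the ample divisor $f^*D$. Its real part is thus spanned by variations of $v$ which leave the complex structure unchanged, to high order, at $f(E)$. It follows that the universal Cauchy--Riemann equation is transverse, and that the jets of $f$ at finitely many points can be varied freely, subject to reality. Varying $c$ makes \eqref{eq:graph} transverse as well.

By the Sard--Smale theorem, for generic $(v,c)$ each of the countably many strata in \ref{D1}--\ref{D3} is cut out transversally. Those of negative dimension are empty, so all solutions are regular.

The set of solutions is compact, by Lemma \ref{lem:confine} and the compactness of analytic cycles of bounded area in a compact set. An analytic cycle close to a smooth reduced curve is locally a graph over it, so it is a nearby smooth curve. A regular solution is therefore isolated, and the set is finite.
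\end{proof}

\subsection{Signs}
Let $(b,C)$ be a regular solution for any family $(J_b)$. Nearby pairs consisting of a point $b'$ and a real $J_{b'}$-holomorphic curve form a manifold of dimension $r+2k$. We orient it by the standard orientation of $\R^r$ and, on the deformation complex of $C$, by the product of
\begin{itemize}
\item $\varepsilon(h,k(\beta'))\,o_{\GW}$ for each real connected component of genus $h$ and class $\beta'$,
\item $(-1)^{1-h+k(\alpha)}$ times the complex orientation of $C_+$ for each doublet, where $C_+$ has genus $h$ and class $\alpha$.
\end{itemize}
All the factors have even dimension. Exchanging the halves of a doublet has no effect, since the complex dimension $2k(\alpha)$ is even. Let $\sgn(C)=\pm1$ be the local intersection number of \eqref{eq:graph} and the incidence conditions. If the structures are integrable near $C$, the orientation used is $o(\cO_C)$, by Proposition \ref{prop:epsilon} and Lemma \ref{lem:signs}(a),(b).

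\section{Counting the solutions}\label{sec:count}

Throughout this section $y=q^{-1}-q$.

\subsection{Stable pairs}
The next computation is the real counterpart of the contribution of a smooth curve in \cite[Sec.~4.2]{PT}.

\begin{prop}\label{prop:PT}
For $(v,c)$ as in Proposition \ref{prop:generic},
\[
\sum_nq^{\,n-k}\,\PT^\R_{n,\beta}(\mu_1,\dots,\mu_l)=\sum_{C}\sgn(C)\,y^{\,k-\chi(\cO_C)},
\]
where $C$ runs over the solutions. All the exponents are non-negative.
\end{prop}
\begin{proof}
\textbf{Step I:} \emph{localization to the solutions.} Let $P$ be the part of $P_n(\cX/B)$ of class $\beta$, for the family \eqref{eq:family}. On $P(\R)$ we have the continuous map $\varphi=b-p(z)-c$ to $\R^r$, where $z$ is the cycle of the pair.

The perfect complex $\mathbb F$ defines a class in topological $K$-theory supported on its support. So $\ch_2(\mathbb F)$ is defined with supports, and extends by zero to $X\times P$. Represent $\mu_j$ by the Thom class of $\Gamma_j$, and let $[0]$ be the Thom class of $0\in\R^r$. Then
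\[
\Theta=\varphi^*[0]\cdot\tau(\mu_1)\cdots\tau(\mu_l)
\]
is supported on the pairs whose cycle is a solution for $(tv,c)$. By Lemma \ref{lem:confine} and the properness recalled in Section \ref{sec:pairs}, the set $\varphi^{-1}(0)$ is compact over $t\in[0,1]$.

The fibre of $P(\R)$ over $t=0$ is an open neighbourhood of the graph of $p+c$ in $\R^r\times P_n(X,\beta)(\R)$. There the integral of $\Theta$ is $\PT^\R_{n,\beta}(\mu_1,\dots,\mu_l)$. By Theorem \ref{thm:orientation} and \ref{V1}, this equals the integral over $t=1$, which is a sum over the solutions.

\textbf{Step II:} \emph{the local model.} Fix a solution $(b,C)$ with normal bundle $N$, and put $m=n-\chi(\cO_C)$. By regularity, the Kodaira--Spencer map $\C^r\to H^1(C,N)$ is surjective. So the relative Douady space $\mathcal D$ over $t=1$ is smooth at $(b,C)$. Let $\mathcal C\to\mathcal D$ be its universal curve.

A stable pair with cycle $C$ has the form $\cO\to\cO_C(\fd)$ with $\deg\fd=m$. In any flat deformation the sheaf remains locally cyclic, so it is a line bundle on a family of smooth curves, and the section defines a relative divisor. Near these pairs the moduli space is thus the smooth space $\Sym^m(\mathcal C/\mathcal D)$.

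Its absolute obstruction bundle has rank $m$, and its fibre at $\fd$ is the cokernel of $\C^r\to H^1(\cT)$. The family of threefolds is locally trivial, so this map lands in $H^1(\mathcal H^0(\cT))$. By Lemma \ref{lem:T}, the obstruction bundle restricts on $\Sym^mC$ to the tautological bundle $(\det N)^{[m]}$, with fibres $H^0(\det N|_\fd)$. The class $\Theta$ is pulled back from $\mathcal D(\R)$, where its local degree is $\sgn(C)$. By \ref{V2}, the contribution of $C$ is
\begin{equation}\label{eq:euler}
\sgn(C)\int_{(\Sym^mC)(\R)}e\bigl((\det N)^{[m]}_\R\bigr).
\end{equation}
The relative orientation here is the one induced by $o$. Consider a divisor $\fd=\fd_++\sigma\fd_+$ with $\fd_+$ disjoint from $\sigma\fd_+$. By Lemma \ref{lem:signs}(c), the relative orientation at $\fd$ is $(-1)^{\deg\fd_+}$ times the one given by the complex structures at $\fd_+$.

\textbf{Step III:} \emph{the Euler number.} The bundle $\det N=K_C\otimes L^2$ is orientable over every oval. On a component of genus $h$ and class $\beta'$ it has degree $2(h-1+k(\beta'))\geq0$. So it can be deformed, through real line bundles, to $\cO_C(\mathfrak a+\sigma\mathfrak a)$, where $\mathfrak a$ is a reduced effective divisor disjoint from $\sigma\mathfrak a$ and
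\[
\deg\mathfrak a=k-\chi(\cO_C)\geq0.
\]
The deformation preserves the Euler number and the description of the relative orientation.

We now express containment of divisors as the vanishing of a tautological section, as in the zero-locus construction of \cite{Mon}. The canonical section of $\cO_C(\mathfrak a+\sigma\mathfrak a)$ induces a section of the tautological bundle which vanishes exactly where $\fd\leq\mathfrak a+\sigma\mathfrak a$. Near such a divisor it is given by evaluation at the distinct points of $\fd$, so the zero is transverse. The real zeros are the divisors $\fd_++\sigma\fd_+$ with $\fd_+\leq\mathfrak a$. The derivative there is complex linear at $\fd_+$, so the index is $(-1)^{\deg\fd_+}$.

Multiplying \eqref{eq:euler} by $q^{n-k}$ and summing over $n$ gives
\[
\sgn(C)\,q^{\chi(\cO_C)-k}\,(1-q^2)^{k-\chi(\cO_C)}=\sgn(C)\,y^{\,k-\chi(\cO_C)}.\qedhere
\]
\end{proof}

\subsection{Cobordism}
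The \emph{type} of a smooth real curve is the list of the genera and classes of its real connected components and of its doublets. The following argument adapts that of Doan--Walpuski \cite{DW2} for complex curves.

\begin{prop}\label{prop:cobordism}
Consider families $((J_b)_b,c)$ all of whose solutions are regular. The solutions of a given type are finite in number, and their signed count does not depend on the family.
\end{prop}
\begin{proof}
Join two such families by a generic path, parametrized by $[0,1]$. Arbitrary real perturbations of the almost complex structures and of $c$ are now allowed. The usual transversality for simple maps \cite{MS,NZ} then applies to all the strata in \ref{D1}--\ref{D3}, and to simple maps with nodal domain. Hence every solution along the path is reduced, and its normalization is an immersion with at most one double point. Such a point lies on $X(\R)$, has distinct tangents, and is disjoint from the $\Gamma_j$.

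Let $\mathcal M$ be the space of triples consisting of a point of the path, a point $b\in\R^r$, and a simple real pseudo-holomorphic map of the given type. We allow the domain to have one real node, but no contracted component. We claim that the solutions in $\mathcal M$ form a compact set.

The points $b$ are bounded by \eqref{eq:graph}. So a sequence of solutions has a Gromov limit, whose cycle is again a solution. By Ekholm--Shende \cite[Thm.~1.1]{ES}, if a limit of maps without contracted components has a contracted component, then its non-contracted part has a critical point, a triple point or a tangency. (To apply this with a fixed target, regard the curves as lying in the fibres of the product of $X$ with the complexified parameter space.) We have excluded all three possibilities. Since the cycle is reduced, the limit is simple, and its only possible node lies over the real double point. This proves the claim. For a single family, the same argument proves finiteness.

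Near this compact set, $\mathcal M$ is a topological manifold of dimension $r+2k+1$, by transversality and gluing at the real node. Its boundary lies over the ends of the path. Smoothing the node in either direction preserves the type, so by \ref{G1} the rule defining $\sgn$ orients this manifold.

Pass to the $l$-th fibre power of the universal curve, with the nodes removed. The function $b-p(z)-c$ and the evaluations map it to $\R^r\times X^l$, and the preimage of $\{0\}\times\prod_j\Gamma_j$ is compact. The intersection numbers at the two ends are therefore equal.
\end{proof}

\subsection{The GW/stable pairs correspondence}

\begin{theorem}\label{thm:BPS}
Let $X$ be a real-oriented smooth projective threefold. In every positive class the coefficient of $\mathsf Z^\R(q)$ is a polynomial in $y$, and
\begin{multline*}
\log\mathsf Z^\R(q)=\sum_{\beta\neq0}\sum_{h\geq0}\varepsilon(h,k(\beta))\,\sE^\R_{h,\beta}(e^\mu)\,y^{h-1+k(\beta)}Q^\beta\\
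+\frac12\sum_{\alpha\neq0}\sum_{h\geq0}\sE_{h,\alpha}(e^{\mu-\sigma^*\mu})\,(iy)^{2h-2+2k(\alpha)}Q^{\alpha-\sigma_*\alpha}.
\end{multline*}
\end{theorem}
\begin{proof}
Polynomiality follows from Propositions \ref{prop:generic} and \ref{prop:PT}.

Fix $\beta$ and the $\Gamma_j$, and choose a generic real $\omega$-compatible structure $J'$ close to $J$. For the constant family $J_b=J'$, equation \eqref{eq:graph} only determines $b$. By \ref{D1}--\ref{D3} all solutions are regular. The same holds for each of the finitely many effective summands of $\beta$, with any subset of the constraints of the right total codimension. By Proposition \ref{prop:cobordism}, we may evaluate the sum in Proposition \ref{prop:PT} using $J'$.

A solution for $J'$ is a disjoint union of real connected curves and doublets, among which the constraints are distributed. By regularity, each piece is cut out by its own constraints. Conversely, any union of such pieces is a solution, so its pieces are distinct and disjoint. The weight $\sgn(C)\,y^{k-\chi(\cO_C)}$ is multiplicative, up to the Koszul signs recorded by the variables $x_a$. By the exponential formula, $\log\mathsf Z^\R$ is the weighted count of the real connected curves and the doublets.

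The real connected curves give the first sum. Next consider a doublet $C_+\sqcup\sigma C_+$, with $C_+$ of genus $h$ and class $\alpha$. Since $\sigma$ reverses the orientation of curves, its class is $\alpha-\sigma_*\alpha$, and inserting $\mu$ on it amounts to inserting $\mu-\sigma^*\mu$ on $C_+$. Its weight is the complex sign of $C_+$ times
\[
(-1)^{1-h+k(\alpha)}\,y^{2k(\alpha)-2+2h}=(iy)^{2h-2+2k(\alpha)}.
\]
Each doublet arises from two curves $C_+$. This gives the second sum.

It remains to see that these counts are the numbers in \ref{G3}, although $J'$ is not generic among non-real structures. Let $z$ be any $J'$-holomorphic cycle of class $\alpha$ meeting the relevant sets $\Gamma_j\cup\sigma\Gamma_j$. Then $z+\sigma z$ is a regular solution. So $z$ is an embedded curve, disjoint from $\sigma z$ and cut out transversally. By the implicit function theorem and the compactness argument of Proposition \ref{prop:cobordism}, the count in each genus is unchanged by all small perturbations of $J'$ and of the constraints. It therefore equals $\sE_{h,\alpha}$. The same argument, with real perturbations, applies to $\sE^\R_{h,\beta}$.
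\end{proof}

\begin{corollary}\label{cor:GWPT}
The real GW/stable pairs correspondence \eqref{eq:main} holds in all positive classes. In particular it holds in all classes for every real-oriented Fano threefold.
\end{corollary}
\begin{proof}
For $q=e^{-u/2}$ we have $y=2\sinh(u/2)$ and $iy=2\sin(iu/2)$. The first identity of \ref{G3} only relates genera of the same parity. By Proposition \ref{prop:epsilon}, it remains true after inserting $\varepsilon$ on both sides. Substitute it in Theorem \ref{thm:BPS}, together with the second identity evaluated at $iu$.
\end{proof}

\subsection{Vanishing and an example}

\begin{corollary}\label{cor:vanishing}
If $\beta$ is positive and $P_{1-h}(X,\beta)(\R)=\emptyset$, then $\sE^\R_{h,\beta}=0$ for all insertions. In particular $\sE^\R_{h,d}=0$ on $\PP^3$ for $h>(d-1)(d-2)/2$.
\end{corollary}
\begin{proof}
Choose $(v,c)$ so that $(v/m,c)$ satisfies Proposition \ref{prop:generic} for every integer $m\geq1$; this is again a residual condition. Suppose that $\sE^\R_{h,\beta}(\mu_1,\dots,\mu_l)\neq0$. By Proposition \ref{prop:cobordism}, for every $m$ there is a connected solution of genus $h$. Its structure sheaf is a real point of $P_{1-h}(\cX/B)$ over $t=1/m$. These points lie in the compact set of Step I of Proposition \ref{prop:PT}. A limit point is a real point of $P_{1-h}(X,\beta)$, a contradiction.

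A Cohen--Macaulay curve $C\subset\PP^3$ of degree $d$ has arithmetic genus at most $(d-1)(d-2)/2$ \cite{Ha}. A stable pair with support $C$ has $\chi(F)\geq\chi(\cO_C)$. This gives the last claim.
\end{proof}

\begin{example}
Take $X=\PP^3$ in degree $2$, with two point insertions. No conic passes through two general conjugate pairs of points, and three pairs of skew lines do. One of these consists of two real lines, with sign $(\pm1)^2=1$. The other two are doublets, each with sign $-1$. Hence
\[
\sum_nq^n\,\PT^\R_{n,2}(\mathrm{pt},\mathrm{pt})=-q^2(1-q^2)^2.
\]
\end{example}

\begin{thebibliography}{99}
\bibitem{AJ} R. Anderson and D. Joyce, \emph{The Pandharipande--Thomas rationality conjecture for superpositive curve classes on projective complex 3-manifolds}, arXiv:2604.05664.
\bibitem{At} M. Atiyah, \emph{Riemann surfaces and spin structures}, Ann. Sci. \'Ecole Norm. Sup. \textbf{4} (1971).
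\bibitem{BHH} I. Biswas, J. Huisman and J. Hurtubise, \emph{The moduli space of stable vector bundles over a real algebraic curve}, Math. Ann. \textbf{347} (2010).
\bibitem{De} P. Deligne, \emph{Le d\'eterminant de la cohomologie}, Contemp. Math. \textbf{67} (1987).
\bibitem{DW1} A. Doan and T. Walpuski, \emph{Castelnuovo's bound and rigidity in almost complex geometry}, Adv. Math. \textbf{379} (2021).
\bibitem{DW2} A. Doan and T. Walpuski, \emph{Counting embedded curves in symplectic 6-manifolds}, arXiv:1910.12338.
\bibitem{ES} T. Ekholm and V. Shende, \emph{Ghost bubble censorship}, arXiv:2212.05835.
\bibitem{GK} D. Gaiotto and A. Kapustin, \emph{Spin TQFTs and fermionic phases of matter}, Internat. J. Modern Phys. A \textbf{31} (2016).
\bibitem{GI} P. Georgieva and E.-N. Ionel, \emph{A Klein TQFT: the local real Gromov--Witten theory of curves}, Adv. Math. \textbf{391} (2021).
\bibitem{GZ1} P. Georgieva and A. Zinger, \emph{Real Gromov--Witten theory in all genera and real enumerative geometry: construction}, Ann. of Math. \textbf{188} (2018).
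\bibitem{GZ2} P. Georgieva and A. Zinger, \emph{Real Gromov--Witten theory in all genera and real enumerative geometry: properties}, J. Symplectic Geom. \textbf{17} (2019), arXiv:1507.06633.
\bibitem{GZ3} P. Georgieva and A. Zinger, \emph{Geometric properties of real Gromov--Witten invariants}, arXiv:2311.11994.
\bibitem{GMT} F. Guaraldo, P. Macr\`{\i} and A. Tancredi, \emph{Topics on real analytic spaces}, Vieweg, 1986.
\bibitem{Ha} R. Hartshorne, \emph{The genus of space curves}, Ann. Univ. Ferrara \textbf{40} (1994).
\bibitem{HT} D. Huybrechts and R. P. Thomas, \emph{Deformation-obstruction theory for complexes via Atiyah and Kodaira--Spencer classes}, Math. Ann. \textbf{346} (2010).
\bibitem{JU} D. Joyce and M. Upmeier, \emph{Orientation data for moduli spaces of coherent sheaves over Calabi--Yau 3-folds}, arXiv:2001.00113.
\bibitem{Le} M. Levine, \emph{The intrinsic stable normal cone}, Algebr. Geom. \textbf{8} (2021).
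\bibitem{LV} M. Levine and A. M. Viergever, \emph{Quadratic Donaldson--Thomas invariants for $(\PP^1)^3$ and some other smooth proper toric threefolds}, arXiv:2503.14420.
\bibitem{MNOP} D. Maulik, N. Nekrasov, A. Okounkov and R. Pandharipande, \emph{Gromov--Witten theory and Donaldson--Thomas theory I, II}, Compos. Math. \textbf{142} (2006).
\bibitem{MS} D. McDuff and D. Salamon, \emph{$J$-holomorphic curves and symplectic topology}, 2nd ed., Amer. Math. Soc., 2012.
\bibitem{Mon} S. Monavari, \emph{Double nested Hilbert schemes and the local stable pairs theory of curves}, Compos. Math. \textbf{158} (2022).
\bibitem{NO} N. Nekrasov and A. Okounkov, \emph{Membranes and sheaves}, Algebr. Geom. \textbf{3} (2016).
\bibitem{NZ} J. Niu and A. Zinger, \emph{Lower bounds for enumerative counts of positive-genus real curves}, Adv. Math. \textbf{339} (2018), arXiv:1511.02206.
\bibitem{PT} R. Pandharipande and R. P. Thomas, \emph{Curve counting via stable pairs in the derived category}, Invent. Math. \textbf{178} (2009).
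\bibitem{Par} J. Pardon, \emph{Universally counting curves in Calabi--Yau threefolds}, arXiv:2308.02948.
\bibitem{Siu} Y.-T. Siu, \emph{Every Stein subvariety admits a Stein neighborhood}, Invent. Math. \textbf{38} (1976).
\bibitem{Wel} J.-Y. Welschinger, \emph{Spinor states of real rational curves in real algebraic convex 3-manifolds and enumerative invariants}, Duke Math. J. \textbf{127} (2005).
\bibitem{Zi} A. Zinger, \emph{A comparison theorem for Gromov--Witten invariants in the symplectic category}, Adv. Math. \textbf{228} (2011).
\end{thebibliography}

\end{document}
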